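\documentclass[letterpaper,10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cO}{\mathcal O}\newcommand{\cL}{\mathcal L}\newcommand{\cZ}{\mathcal Z}
\newcommand{\cP}{\mathcal P}\newcommand{\cN}{\mathcal N}\newcommand{\cA}{\mathcal A}
\newcommand{\NN}{\mathbf N}\newcommand{\ZZ}{\mathbf Z}\newcommand{\bA}{\mathbf A}
\newcommand{\Div}{\mathrm{Div}}\newcommand{\Fil}{\mathrm{Fil}}\newcommand{\gr}{\mathrm{gr}}
\newcommand{\CH}{\mathrm{CH}}\newcommand{\HH}{\mathrm{HH}}\newcommand{\ev}{\mathrm{ev}}
\newcommand{\tr}{\mathrm{tr}}\newcommand{\Spec}{\operatorname{Spec}}
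\newcommand{\dlog}{\operatorname{dlog}}\newcommand{\dv}{\operatorname{div}}

\title{Flops, algebraic correspondences, and crystalline cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We show that two smooth projective varieties in characteristic $p$ which differ by a flop, or which are minimal models over a common base, are related by an algebraic cycle inducing isomorphisms on Hodge, de Rham, and integral crystalline cohomology. Their Hodge--de Rham, HKR, and Tate spectral sequences are isomorphic. There is no restriction on $p$ or on the dimension, and resolution of singularities is not used.

\paragraph{Mathematics Subject Classification 2020.} 14E05, 14E18, 14F30, 14F40, 14G17.
\end{abstract}

\section{Introduction}

Let $X$ and $Y$ be birational smooth projective varieties of dimension $n$. They are called {\bf $K$-equivalent} if the divisors on $X$ and $Y$ of a rational $n$-form have the same pullback to the normalized graph of the birational map. If this map commutes with morphisms $X\to Z\leftarrow Y$, we say that they are $K$-equivalent over $Z$.

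Over the complex numbers, $K$-equivalent varieties have the same Betti and Hodge numbers, by work of Batyrev, Kontsevich, and Denef--Loeser \cite{Bat,DL}, and the same integral cohomology groups \cite{SS}. These theorems are proved by counting. Wang has conjectured that an algebraic correspondence lies behind them; see \cite{Wang}.

In characteristic $p$, counting points still gives the Betti numbers, but it detects neither Hodge numbers nor crystalline torsion. Even a derived equivalence would not settle the matter. Antieau--Bhatt--Mathew \cite{ABM} showed that the Hochschild--Kostant--Rosenberg (HKR) spectral sequence
\[E_2^{q,-i}=H^q(X,\Omega^i_X)\Rightarrow H^{q-i}(\HH(X/k))\]
need not degenerate, and Addington--Bragg and Petrov \cite{AB} found derived equivalent varieties with different Hodge numbers. We ask whether these pathologies can be created or destroyed by a flop.

The cohomology of $\cO_X$ and $\omega_X$ is a birational invariant by Chatzistamatiou--R\"ulling \cite{CR}, as is the torsion in $H^3_{\mathrm{crys}}$ by Pagano--Valloni \cite{PV}. De Fernex and Mere asked whether $K$-equivalent varieties have the same Hodge numbers. Annala--Satriano--Sundbo \cite{ASS} prove this, along with the equality of other numerical invariants, assuming a weak form of resolution of singularities. Proofs of resolution have recently been announced (see \cite{JS,Tian}); we make no use of them. Our main result is unconditional and produces a correspondence.

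\begin{theorem}\label{thm:main}
Let $k$ be an algebraically closed field of characteristic $p>0$. Let $X$ and $Y$ be smooth projective $n$-dimensional $k$-varieties which are $K$-equivalent over a projective variety $Z$. Suppose that $K_X$ or $-K_X$ is nef over $Z$. Then there is a cycle $\Phi\in\CH^n(X\times Y)$ such that
\[\Phi_*\colon H^q(X,\Omega^i_X)\to H^q(Y,\Omega^i_Y)\]
is an isomorphism for all $i$ and $q$.
\end{theorem}

The theorem applies to any two projective crepant resolutions of a projective variety, and so to every flop between smooth projective varieties. Nothing is assumed about the exceptional loci. It also applies whenever $X$ and $Y$ are birational over $Z$ and both $K_X$ and $K_Y$ are nef over $Z$, since $K$-equivalence then follows from the negativity lemma \cite[Lemma 3.39]{KM}. This includes birational Calabi--Yau varieties. We do not treat arbitrary $K$-equivalences; see Remark~\ref{rem:nef}.

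Since $\Phi$ is algebraic, it acts on the other $p$-adic theories as well.

\begin{theorem}\label{thm:other}
In the situation of Theorem~\ref{thm:main}, the following assertions hold.
\begin{enumerate}
\item[{\rm (a)}] The cycle $\Phi$ induces an equivalence $R\Gamma_{\mathrm{crys}}(X/W(k))\simeq R\Gamma_{\mathrm{crys}}(Y/W(k))$. In particular, $X$ and $Y$ have the same crystalline torsion.
\item[{\rm (b)}] The Hodge--de Rham, HKR, and Tate spectral sequences of $X$, as defined in \cite[\S3]{ABM}, are isomorphic to those of $Y$.
\end{enumerate}
\end{theorem}

Our method is to build a single complex from the algebraic loop space of a common affine open subset $U$ of $X$ and $Y$. Each of the two compactifications filters this complex, and each filtration computes its generic rank. Write $H^{i,q}(-)=H^q(-,\Omega^i)$.

\begin{theorem}\label{thm:complex}
In the situation of Theorem~\ref{thm:main}, let $B=\mathbf P^{n+2}$. There are a power series ring $\Lambda=k[[S_1,\dots,S_s]]$, a bigraded complex $C$ of $\Lambda$-modules, and maps
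\[H^{i,q}(B\times X)\otimes\Lambda\xrightarrow{\ \sigma_X\ }H^{i,q}(C)\xleftarrow{\ \sigma_Y\ }H^{i,q}(B\times Y)\otimes\Lambda\]
which, for $q\leq n$, are injective with finitely generated torsion cokernels.
\end{theorem}

We then show that $\sigma_Y^{-1}\sigma_X$ can be approximated by algebraic cycles.

The strategy is that of McLean \cite{McL}, who compared birational complex Calabi--Yau manifolds by deforming the symplectic cohomology of $U$. Algebraic models of Floer theory using arcs and loops were proposed by Arkhipov--Kapranov \cite{AK}, whose shift operators we use, and by Budur \cite{Bud}. Factorization of loop spaces and the use of nilpotent poles come from Kapranov--Vasserot \cite{KV}. Our finite-dimensional models follow Drinfeld \cite{Dri} and the Zastava spaces of \cite{FM}. The factor $B$ approximates the classifying stack of the group of loop rotations, in the manner of \cite{Tot,ABM}. It is what makes coherent cohomology of loop spaces finite dimensional.

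\medskip\noindent
{\bf Conventions.} We fix $k,X,Y,Z$ as in Theorem~\ref{thm:main}. Varieties are irreducible, and $0\in\NN$. Inequalities between vectors are taken componentwise. We abbreviate ``finitely presented'' to f.p.

\section{Currents}

In this section, we recall a chain-level model for Hodge cohomology which also makes sense on singular schemes, and we extend it to infinite-dimensional ones.

\begin{notation}
For a $k$-scheme $\Sigma$ of finite type with residue complex $\mathcal K_\Sigma$, the complex of {\bf currents} is
\[D(\Sigma)=\mathrm{Hom}_{\cO_\Sigma}(\Omega^*_\Sigma,\mathcal K_\Sigma)=\bigoplus_{\xi\in\Sigma}D_\xi(\Sigma).\]
Its differential $\partial$ is induced by that of $\mathcal K_\Sigma$ and is $\cO_\Sigma$-linear. A current at $\xi$ which pairs with $j$-forms has {\bf level} $\dim\overline{\{\xi\}}-j$. For a locally closed subset $T$, we write $D_T(\Sigma)$ for the subquotient complex $\bigoplus_{\xi\in T}D_\xi(\Sigma)$.

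We use the following standard facts; see \cite{Yek} and \cite[\S\S2--3]{CR}.
\begin{enumerate}
\item[(a)] The group $D_\xi(\Sigma)$ depends only on the infinitesimal neighborhoods of $\xi$, and $\partial$ maps it to currents at immediate specializations of $\xi$. For smooth $\Sigma$, the complex $D(\Sigma)$ is the Cousin resolution of $\bigoplus_i\Omega^i_\Sigma$. The term $H^q_\xi(\Omega^i)$, with $q=\operatorname{codim}\xi$, has level $i-q$.
\item[(b)] There are traces for proper maps and pullbacks for smooth maps. They preserve the level and satisfy base change. If $\Sigma\subset\Sigma'$ is closed with ideal $I$, then $D(\Sigma)\subset D(\Sigma')$ is the annihilator of $I$ and $dI$.
\item[(c)] Each point has a fundamental current $[\xi]$ of level zero, and $\partial[\xi]=0$. These currents represent cycle classes. They are compatible with traces, smooth pullbacks, and proper intersections. External product with $[\xi]$ is a chain map. For $u\in k(\xi)^\times$, we have $\partial(\dlog u\cdot[\xi])=\pm[\dv u]$.
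\end{enumerate}
\end{notation}

\begin{construction}[The order filtration]\label{con:order}
Let $T\subset\Sigma$ be an immersion of smooth schemes, with ideal $I$ and normal bundle $N$. Filter $\Omega_\Sigma^*$ by the powers of $I$, and refine by the powers of $dI$. Dually, $D_T(\Sigma)$ acquires an exhaustive increasing filtration, indexed lexicographically by $(j,l)\in\NN^2$, with graded pieces
\[D(T)\otimes\Gamma^jN\otimes\wedge^lN.\]
Here $\Gamma^j$ is the divided power, and the factor $\wedge^l$ lowers the level by $l$. The first step is $D(T)$. The filtration is compatible with smooth pullback. It is strictly compatible with embedding $\Sigma$ in a larger smooth scheme, as the induced maps on graded pieces are injective.
\end{construction}

\begin{definition}
A scheme is {\bf placid} if it is the limit $\Sigma=\varprojlim\Sigma_M$ of a tower of finite type $k$-schemes whose transition maps are Zariski locally trivial bundles of affine spaces. By a {\bf point} of $\Sigma$ we always mean the generic point of the preimage of a subvariety of some $\Sigma_M$. We set $D(\Sigma)=\varinjlim D(\Sigma_M)$.
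\end{definition}

A formally smooth map from $\Sigma$ to a scheme of finite type factors through some $\Sigma_M$. The resulting map is smooth, because points of $\Sigma_M$ with values in Artin local rings lift to $\Sigma$. It follows that points and currents do not depend on the tower. It also follows that currents pull back along a map $\Sigma\to\Sigma'$ whose composites to all $\Sigma'_M$ are formally smooth; we call such a map {\bf smooth}.

An f.p.\ locally closed subscheme of a placid scheme is placid. For a union of placid schemes along f.p.\ closed immersions, we define $D$ as the union of the complexes of currents.

\section{Loop spaces}

\begin{notation}
A prime divisor on the normalized graph is exceptional over $X$ exactly when it occurs in the relative canonical divisor, and similarly for $Y$. So $X$ and $Y$ have a common open subset $X^\circ$ whose complement in each has codimension at least two.

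Choose an affine open $U\subset X^\circ$ with an \'etale map $x\colon U\to\bA^n$. We take $U$ small enough to miss an effective ample divisor on $X$, one on $Y$, and the pullback of one on $Z$. Let $E_1,\dots,E_s$ be the prime divisors outside $U$; they are the same for $X$ and $Y$. Choose $h,h',\zeta,\kappa\in\ZZ^s$ as follows.
\begin{itemize}
\item The entries of $h$ and $h'$ are positive, $\sum h_aE_a$ is very ample on $X$, and $\sum h'_aE_a$ is very ample on $Y$.
\item On both $X$ and $Y$, the divisor $\sum\zeta_aE_a$ is the pullback of the ample divisor on $Z$.
\item We have $\sum\kappa_aE_a=\dv(dx_1\wedge\dots\wedge dx_n)$.
\end{itemize}

Put $m=n+2$, $B=\mathbf P^m$, and $\Theta=\cO_B(-1)$. Let $\bA\to B$ be the total space of $\Theta$, with zero section $\mathbf 0$. All spaces in this section are defined over $B$. They are obtained from spaces with a $\mathbf G_m$-action by twisting with $\Theta$. For local statements we trivialize $\Theta$ and write $t$ for the coordinate on $\bA$.
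\end{notation}

\subsection{Loops with moving poles}

\begin{definition}
For $e\in\ZZ^s$ and $b\in\NN$, let $\Div^b_e$ classify tuples $\Delta=(\Delta_1,\dots,\Delta_s)$ of divisors on $\bA$ such that $\Delta_a+b\mathbf 0$ is cut out by a monic polynomial $Q_a$ of degree $e_a+b$. Set $\Div_e=\bigcup_b\Div_e^b$. For $\Delta\in\Div_e^b(R)$, put $g=t\prod Q_a$ and let $\cO_\Delta$ be the $g$-adic completion of $R[t]$. The {\bf loop space} is
\[\cL_e(R)=\{(\Delta,\gamma):\Delta\in\Div_e(R),\ \gamma\in U(\cO_\Delta[1/g])\}.\]
Its {\bf central fiber} is the locus $\Delta=e\mathbf 0$. For $c\in\ZZ^s$, adding $c\mathbf 0$ to $\Delta$ gives an isomorphism $S^c\colon\cL_e\to\cL_{e+c}$.

For $d\in\NN^s$, define $\cL_d^\circ$ in the same way, using effective divisors of degree $d$ disjoint from $\mathbf 0$ and taking $g=\prod Q_a$.
\end{definition}

Write $U=\Spec k[x_1,\dots,x_n,y_1,\dots,y_r]/(F_1,\dots,F_r)$, with $\det(\partial F/\partial y)$ invertible on $U$. Let $\cL_e^{b,N}\subset\cL_e$ be the closed subscheme where $\Delta\in\Div_e^b$ and all coordinates of $\gamma$ lie in $g^{-N}\cO_\Delta$. These exhaust $\cL_e$ along f.p.\ closed immersions.

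\begin{lemma}\label{lem:placid}
The following assertions, and their analogues for $\cL^\circ_d$, hold.
\begin{enumerate}
\item[{\rm (a)}] For $M\gg0$, the group $(g^M\cO_\Delta)^n$ acts freely on $\cL_e^{b,N}$ by translating $x$, with quotient of finite type. In particular, $\cL_e^{b,N}$ is placid.
\item[{\rm (b)}] Let $T\subset\cL_e^{b,N}$ be an f.p.\ locally closed subscheme. The completion of $\cL_e$ along $T$ is a filtered union of formal schemes each of which is, \'etale locally and up to a factor $\bA^\infty$, the completion along a subscheme of a smooth scheme over some $\Div_e^{b'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The inverse of $\partial F/\partial y$ is given by polynomials modulo $F$. Newton's method therefore gives a constant $M_0$, depending only on $N$ and $F$, with the following property for $M\gg0$. If $x,y$ have entries in $g^{-N}\cO_\Delta$ and $F(x,y)\equiv0\bmod g^M$, there is a unique $y'\equiv y\bmod g^{M-M_0}$ with $F(x,y')=0$.

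This defines the action. A slice for it is the locus where $g^Nx$ is a polynomial of degree less than $(N+M)\deg g$. By truncating $y$ and applying Newton's method again, we exhibit the slice as a retract of a finite type affine scheme of approximate solutions. This proves (a).

As $U\to\bA^n$ is \'etale, the map $(\Delta,\gamma)\mapsto(\Delta,x(\gamma))$ is formally \'etale. So the completion in (b) is the union of the formal neighborhoods of the unramified maps from $T$ to the bundles $(g^{-N'}\cO_\Delta)^n$ over $\Div_e^{b'}$. After dividing by the group in (a), these are unramified maps of finite type schemes with smooth targets. \'Etale locally, they are closed immersions.
\end{proof}

The {\bf dimension} of a point of $\cL_e^{b,N}$ is defined to be the dimension of its image in the quotient of (a), minus $nM\deg g$. This integer does not depend on $b$, $N$, or $M$.

If two monic polynomials are coprime, the completion along their product is the product of the completions. Adding divisors therefore gives associative {\bf factorization maps}
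\[\mu\colon(\cL_e\times_B\cL_d^\circ)^{\mathrm{disj}}\to\cL_{e+d},\qquad
\mu\colon(\cL^\circ_{d'}\times_B\cL_d^\circ)^{\mathrm{disj}}\to\cL^\circ_{d'+d},\]
defined where the two tuples of divisors are disjoint. They are base changes of the addition maps for disjoint divisors, and so are \'etale. Let $\Sigma_e\subset\cL_{e+d}$ be the stratum where $\Delta-e\mathbf 0$ is effective and disjoint from $\mathbf 0$. Then $\mu^{-1}(\Sigma_e)$ is the product of the central fiber of $\cL_e$ with $\cL_d^\circ$, and it maps isomorphically to $\Sigma_e$.

\subsection{Loops which extend to $X$}

Let $J\to B$ be the space of arcs in $X$ parametrized by the formal neighborhood of $\mathbf 0$. It is placid, and $\ev\colon J\to B\times X$ is a limit of affine space bundles. For an arc $V$, let $o(V)=(\mathrm{ord}_VE_a)_a$. Put $J^d=\{o=d\}$.

\begin{lemma}\label{lem:bounded}
For each $q$, the function $o$ is bounded on the points of $J$ of codimension at most $q$.
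\end{lemma}

\begin{proof}
The closed sets $\{o_a\geq r\}$ decrease with $r$, and each is pulled back from a jet scheme. If their codimensions were bounded, they would eventually share an irreducible component. All arcs in that component would lie in $E_a$. But every jet extends to an arc which does not lie in $E_a$.
\end{proof}

\begin{definition}
For $d\in\NN^s$, let $\cZ_d\subset\cL_d$ classify the pairs $(\Delta,\gamma)$ such that $\Delta$ is effective, $\gamma$ extends to a point of $X(\cO_\Delta)$, and $\gamma^*E_a=\Delta_a$ for all $a$. Define $\cZ^\circ_d\subset\cL_d^\circ$ in the same way. Let $\rho\colon\cZ_d\to J$ be restriction to the formal neighborhood of $\mathbf 0$.
\end{definition}

These conditions are local along $\Delta$. Thus $\mu^{-1}(\cZ_{d'+d})=(\cZ_{d'}\times_B\cZ^\circ_d)^{\mathrm{disj}}$, and similarly for $\cZ^\circ$.

\begin{proposition}\label{prop:Z}
\begin{enumerate}
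\item[{\rm (a)}] The spaces $\cZ_d$ and $\cZ^\circ_d$ are f.p.\ locally closed subschemes of $\cL_d^{0,N}$ and its analogue, for some $N$. They are smooth over $B$, and their generic points have dimension $m-\kappa\cdot d$.
\item[{\rm (b)}] The map $\rho$ is smooth. It identifies the completion of $\cZ_d$ along its central fiber with the completion of $J$ along $J^d$.
\item[{\rm (c)}] The cycle $[\cZ_d^\circ]$ on $\cL^\circ_d$ is unchanged if $X$ is replaced by $Y$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $u_j\in\cO(U)$ be a basis of $H^0(X,\cO(\sum h_aE_a))$. We first require the elements $u_j(\gamma)\prod Q_a^{h_a}$ to lie in $\cO_\Delta$ and to generate the unit ideal. This is an f.p.\ locally closed condition. It says that $\gamma$ extends to $X$ and that $\sum h_a\gamma^*E_a=\sum h_a\Delta_a$. We then require the equation of $\gamma^*E_a$ to vanish on $\Delta_a$, which is an f.p.\ closed condition. As $h_a>0$, the two conditions together define $\cZ_d$. They also bound the poles of $\gamma$.

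Let $R'\to R$ be a square-zero extension and let $(\Delta,\gamma)\in\cZ_d(R)$. The completion of $R'[t]$ along a monic lift of $g$ does not depend on the lift. Since $X$ is smooth, $\gamma$ lifts to a point $\gamma'$ over this completion, and a finite jet of $\gamma'$ at $\mathbf 0$ may be prescribed. By Weierstrass division, $\gamma'^*E_a$ is cut out by a unique monic lift of $Q_a$. This proves the smoothness assertions. If $\Delta$ is congruent to $d\mathbf 0$ modulo a nilpotent ideal, then $\cO_\Delta=R[[t]]$, and the same uniqueness gives the rest of (b).

We also see that the tangent space of $\cZ_d$ relative to $B$ is $\gamma^*T_X$. The map $dx$ embeds it as a lattice in $\cO_\Delta[1/g]^n$, and the determinant of this map has divisor $\sum\kappa_a\Delta_a$. So $\gamma^*T_X/(g^M\cO_\Delta)^n$ has dimension $nM\deg g-\kappa\cdot d$. This completes the proof of (a) for $\cZ_d$, and the argument for $\cZ_d^\circ$ is identical.

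For (c), consider the universal divisor $\Delta_a$, which is finite and flat over $\cZ^\circ_d$. The evaluation map $\Delta_a\to E_a$ is smooth: in the lifting argument above, we may prescribe the value of $\gamma'$ at a lift of a given point of $\Delta_a$. Hence generic points of $\Delta_a$ map to the generic point of $E_a$. At a generic point of $\cZ^\circ_d$, the map $\gamma$ therefore factors through $X^\circ$. The same holds for $Y$, so the two spaces have a common dense open subset.
\end{proof}

A loop over a field extends uniquely to an arc in $X$. By Proposition~\ref{prop:Z}, the central fiber of $\cL_e$ is thus the disjoint union of f.p.\ locally closed copies of the schemes $J^d$. Its points are the pairs $(V,e)$, with $V$ a point of $J$, and
\begin{equation}\label{eq:dim}
\dim(V,e)=m-\kappa\cdot o(V)-\operatorname{codim}_JV.
\end{equation}
We call $c(V,e)=e-o(V)\in\ZZ^s$ the {\bf index} of the point. It depends on the choice of $X$ rather than $Y$.

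\begin{lemma}\label{lem:common}
The functions $\zeta\cdot c$, $\kappa\cdot c$, and $\operatorname{codim}V$ on central points are the same for $X$ and for $Y$.
\end{lemma}

\begin{proof}
A loop extends to an arc in the normalized graph. There the pullbacks of $\sum\zeta_aE_a$ from $X$ and $Y$ agree, and so do those of $\sum\kappa_aE_a$. This gives the first two assertions, and the third follows from \eqref{eq:dim}.
\end{proof}

\begin{lemma}[Bubbling]\label{lem:bubble}
Let $(V,e)$ have index $c$. Suppose that a point of $\mu((V,e)\times_B\cZ_d^\circ)$ specializes to a central point $(V',e+d)$ of index $c'$. Then there is an effective $1$-cycle $\beta$ on $X$, defined over an extension of $k$, such that $c'_a-c_a=E_a\cdot\beta$ for all $a$.
\end{lemma}

\begin{proof}
Realize the specialization by a point $(\Delta,\gamma)$ with values in $R=k'[[\epsilon]]$. To do so, choose a discrete valuation ring at a finite level, adjoin the remaining coordinates as generic units, and complete. As $g$ is a power of $t$ modulo $\epsilon$, we have $\cO_\Delta=k'[[\epsilon,t]]$. So $\gamma$ is a rational map from a regular surface germ to $X$. Away from the closed point it is a morphism, and $\gamma^*E_a=\Delta_a-c_a\mathbf 0$ there, as one reads off from the generic point of $\Spec R$.

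Resolve $\gamma$ to a morphism $\tilde\gamma$ by blowing up points. Write $\dv(\epsilon)=D_0+D_1$, where $D_0$ is the strict transform and $D_1$ is effective and exceptional. Put $\beta=\tilde\gamma_*D_1$. Exceptional curves have intersection number zero with $\dv(\epsilon)$. Hence
\[e_a+d_a-c_a=\tilde\gamma^*E_a\cdot\dv(\epsilon)=o_a(V')+E_a\cdot\beta.\qedhere\]
\end{proof}

\section{The complex}\label{sec:complex}

We now define a differential on central currents. It records what happens when points of $\Delta$ collide with $\mathbf 0$. Fix an auxiliary smooth projective variety $P$, and let $G_e(P)$ be the group of currents on $\cL_e\times P$ at central points. We continue to write these points as $(V,e)$, where now $V$ is a point of $J\times P$. The results of the previous section apply unchanged, except that $\dim P$ is added to \eqref{eq:dim}.

\begin{construction}
Let $\alpha\in G_e(P)$ and $d\in\NN^s$. Locally on $B$ our spaces are products, so we may form the current $\alpha\times_B[\cZ^\circ_d]$. It is the pullback under $\mu$ of a unique current $\iota_d(\alpha)$ on $\cL_{e+d}\times P$ at points of the stratum $\Sigma_e\times P$. The map $\iota_d$ is injective. We define
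\[\partial_d\colon G_e(P)\to G_{e+d}(P)\]
by taking the components of $\partial\iota_d(\alpha)$ at central points. By Proposition~\ref{prop:Z}(c), these maps are the same for $X$ and $Y$.
\end{construction}

\begin{lemma}\label{lem:square}
We have $\partial\iota_d=\sum_{d'\leq d}\iota_{d-d'}\partial_{d'}$ and $\sum_{d'\leq d}\partial_{d-d'}\partial_{d'}=0$.
\end{lemma}

\begin{proof}
The current $\partial\iota_d(\alpha)$ lives on the strata $\Sigma_{e+d'}$ with $0\leq d'\leq d$. To find its component on one of them, pull back along the \'etale map $\mu$ from $(\cL_{e+d'}\times_B\cL^\circ_{d-d'})^{\mathrm{disj}}$. Since the cycles $[\cZ^\circ]$ factorize,
\[\mu^*\iota_d(\alpha)=\iota_{d'}(\alpha)\times_B[\cZ^\circ_{d-d'}].\]
The boundary of this current is $\partial\iota_{d'}(\alpha)\times_B[\cZ^\circ_{d-d'}]$. Its component over $\Sigma_{e+d'}$ is $\partial_{d'}\alpha\times_B[\cZ^\circ_{d-d'}]$. This proves the first formula. For the second, apply $\partial$ to the first and take central components.
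\end{proof}

Thus $\sum_d\partial_d$ is a differential. Suppose that it has a nonzero component from a point of index $c$ and codimension $q$ to one of index $c'$ and codimension $q'$. The operator $\iota_d$ lowers dimensions by $\kappa\cdot d$, and $\partial$ lowers them by one. So \eqref{eq:dim} gives
\begin{equation}\label{eq:degree}
q'=q+1+\kappa\cdot(c'-c).
\end{equation}
Lemma~\ref{lem:bubble} gives two further constraints. First, by ampleness,
\begin{equation}\label{eq:ample}
h\cdot c'\geq h\cdot c,\quad\text{with equality only if }c'=c.
\end{equation}
Second, choose the sign so that $\pm K_X$ is nef over $Z$, and put $\tau=(\zeta\cdot c,\pm\kappa\cdot c)$. Then $\tau$ does not decrease in the lexicographic order. Indeed, $\zeta\cdot(c'-c)\geq0$, and if equality holds then $\beta$ is contracted over $Z$, so that $\pm K_X\cdot\beta\geq0$.

Let $\delta$ be the sum of the components of $\sum_d\partial_d$ which preserve $\tau$. By monotonicity, $\delta^2=0$. By \eqref{eq:degree}, $\delta$ raises the codimension by exactly one.

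\begin{definition}
On $\Div_e$, let
\[\cP=\bigoplus_a\cO(\Delta_a+\infty\mathbf 0)/\cO(\Delta_a),\]
a union of vector bundles. Let $f$ be the section of $\cP$ given by $1$ in each summand. Its zero locus is the locus of effective divisors.

A current at $(V,e)$ has {\bf bidegree} $(i,q)$ if $V$ has codimension $q$ and the current has level $i-q$. We set
\[C^{i,q}(P)=\prod_{e\in\NN^s}\{\alpha\in G_e^{i,q}(P):f\alpha=0\},\]
with the differential $\delta$ of bidegree $(0,1)$. We write $C=C(\Spec k)$.
\end{definition}

The pair $\mu^*(\cP,f)$ is pulled back from the first factor, so $\delta$ preserves the condition $f\alpha=0$. For $e\notin\NN^s$, this condition forces $\alpha=0$. The shifts $S^c$ with $c\in\NN^s$ preserve the condition and commute with $\delta$. They make $C(P)$ a complex of modules over $\Lambda=k[[S_1,\dots,S_s]]$. By Lemma~\ref{lem:common}, \emph{this bigraded complex is the same for $X$ and $Y$}.

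We will use three further structures on it.

\begin{construction}\label{con:structure}
\begin{enumerate}
\item[(a)] Restricting to the points over an open subset of $B\times P$ exhibits $C(P)$ as the global sections of a complex of flasque $\Omega^*_{B\times P}$-modules. Hence $H^{*,*}(B\times P)$ acts on its cohomology. The trace along $P$ commutes with each $\iota_d$ and gives a chain map $\tr_P\colon C(P\times P')\to C(P')$, linear over $\Omega^*_{B\times P'}$.
\item[(b)] An element of $C(P)$ is {\bf algebraic} if its components are integer multiples of fundamental currents. Algebraic elements are cocycles, because $\iota_d$ takes fundamental currents to sums of fundamental currents.
\item[(c)] Let $\Fil_X^r$ consist of the elements which live at points with $h\cdot c\geq r$. This is a subcomplex by \eqref{eq:ample}, and it is preserved by the operations in (a). We give $S_a$ weight $h_a$. In each degree $c-e$ is bounded by Lemma~\ref{lem:bounded}, so the filtration is complete and $\Fil_X^r$ is everything for $r\ll0$. Again by \eqref{eq:ample},
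\[\gr_X^rC=\bigoplus_{h\cdot c=r}\gr_c,\]
where $\gr_c$ consists of the elements of index $c$. Its differential consists of all components of $\sum\partial_d$ which preserve $c$. We define $\Fil_Y$ in the same way, using $h'$ and the index for $Y$.
\end{enumerate}
\end{construction}

\begin{remark}\label{rem:nef}
The nefness hypothesis is used only to prove that $\delta^2=0$. Without it, a curve of canonical degree zero may break into curves of positive and negative degree, and we do not know how to obtain a complex graded by codimension.
\end{remark}

\section{The graded pieces}

In this section, we compute the cohomology of $\gr_c$ and prove Theorem~\ref{thm:complex}.

Let $G_c(\wedge^u\cP)$ be the complex of all central currents of index $c$ with coefficients in $\wedge^u\cP$, without the condition $f\alpha=0$ and without restriction on $e$. The constructions of \S\ref{sec:complex} apply with these coefficients, since $\mu^*\cP$ is pulled back from the first factor.

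\begin{lemma}\label{lem:koszul}
The sequence $0\to\gr_c\to G_c(\cO)\xrightarrow{f}G_c(\cP)\xrightarrow{f}G_c(\wedge^2\cP)\to\cdots$ is exact.
\end{lemma}

\begin{proof}
We check this at each point. On $\Div_e^b$, the section $f$ lies in the subbundle $\bigoplus_a\cO(\Delta_a+b\mathbf 0)/\cO(\Delta_a)$. It is a regular section of this subbundle, or it vanishes nowhere. By Lemma~\ref{lem:placid}(b), our sequence is a filtered union of dual Koszul complexes on smooth schemes over the $\Div^b_e$. They are exact because the currents at a point of a smooth scheme form an injective module over the local ring.
\end{proof}

Let $\cA$ be the sheaf of invariant vector fields on the $\mathbf G_m^s$-torsor defined by the line bundles $\cO_X(E_a)$. It is an extension of $T_X$ by $\cO_X^s$. Writing $\gamma$ for the universal arc, define sheaves on $J$ by
\[\cN=\gamma^*\cA(\infty\mathbf 0)/\gamma^*\cA,\qquad
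\cP_c=\bigoplus_a\gamma^*\cO(E_a)(\infty\mathbf 0)\big/\gamma^*\cO(E_a)(c_a\mathbf 0).\]
Both are unions of vector bundles. The restriction of $\cP$ to $S^c\cZ_d$ is $\rho^*\cP_c$.

\begin{proposition}\label{prop:symbols}
The complex $G_c(\wedge^u\cP)$ has an exhaustive increasing filtration, indexed lexicographically by $(j,l)\in\NN^2$, with graded pieces
\[D(J)\otimes\Gamma^j\cN\otimes\wedge^l\cN\otimes\wedge^u\cP_c.\]
In Hodge degree $i$, this piece computes $R\Gamma(J,\Omega_J^{i+l}\otimes\Gamma^j\cN\otimes\wedge^l\cN\otimes\wedge^u\cP_c)$.
\end{proposition}

\begin{proof}
The coefficients play no role, so we omit them and shift to $c=0$. By Lemma~\ref{lem:bounded}, in any bounded range of degrees all points satisfy $o(V)\leq d$ for some $d$. By Lemma~\ref{lem:square}, the maps $\iota_{d-o(V)}$ then embed $G_0(\cO)$ as a subcomplex of $D_{\cZ_d}(\cL_d)$. By Lemma~\ref{lem:placid}(b) and Proposition~\ref{prop:Z}(a), Construction~\ref{con:order} applies to the latter complex. Its graded pieces are $D(\cZ_d)\otimes\Gamma^jN_d\otimes\wedge^lN_d$, where $N_d$ is the normal sheaf of $\cZ_d$ in $\cL_d$. We give $G_0(\cO)$ the induced filtration.

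We next construct a map $\rho^*\cN\to N_d$. Let $s_a$ be the canonical section of $\cO(E_a)$, and let $v$ be a section of $\gamma^*\cA$ over $\cO_\Delta[1/t]$. Deform $\gamma$ by the image of $v$ in $\gamma^*T_X$, and deform $\Delta_a$ by the polar part of $v(s_a)/s_a$. This is a tangent vector to $\cL_d$, and it is tangent to $\cZ_d$ if $v$ is regular. So we obtain the required map.

On the completion along the central fiber, this map is an isomorphism. Indeed, there $\cO_\Delta=R[[t]]$, and the tangent space to $\cL_d$ relative to $B$ is
\[\gamma^*T_X[1/t]\oplus(R((t))/R[[t]])^s.\]
The $s_a$ split $\cA$ over $U$, so this space is $\gamma^*\cA[1/t]/R[[t]]^s$. The tangent space to $\cZ_d$ is $\gamma^*\cA/R[[t]]^s$.

Now let $o(V)=d'$. Near the points of $\mu((V,d')\times_B\cZ^\circ_{d-d'})$, factorization splits $N_d$ as the sum of $N_{d'}$ and the normal sheaf of $\cZ^\circ_{d-d'}$. On the infinitesimal neighborhoods of these points, $\rho^*\cN$ maps isomorphically onto the first summand. By Proposition~\ref{prop:Z}(b), the graded pieces of $D_{(V,d')}(\cL_{d'})$ are $D_V(J)\otimes\Gamma^j\cN\otimes\wedge^l\cN$. The map $\iota_{d-d'}$ is smooth pullback to $\cL_{d'}\times_B\cZ^\circ_{d-d'}$ followed by an immersion, and in this chart $\rho$ depends only on the first factor. So $\iota_{d-d'}$ is strict, and on graded pieces it is given by
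\[\rho^*\colon D(J)\otimes\Gamma^j\cN\otimes\wedge^l\cN\to D(\cZ_d)\otimes\Gamma^jN_d\otimes\wedge^lN_d.\]
This is a chain map, and it is injective in our range of degrees. It therefore identifies the graded pieces of $G_0(\cO)$ together with their differentials.

The last assertion follows from the Cousin resolutions on the jet schemes by passing to the colimit.
\end{proof}

For $c\geq0$, the first step $D(J)$ of the filtration of $G_c(\cO)$ is killed by $f$. So it is a subcomplex of $\gr_c$. The same holds with a parameter variety $P$.

\begin{proposition}\label{prop:graded}
Fix $i$, and let $q<m$.
\begin{enumerate}
\item[{\rm (a)}] For $c\geq0$, the map $\ev^*\colon H^{i,q}(B\times X)\to H^{i,q}(\gr_c)$ is an isomorphism.
\item[{\rm (b)}] The $k[S_1,\dots,S_s]$-module $\bigoplus_{c\in\ZZ^s}H^{i,q}(\gr_c)$ is finitely generated.
\end{enumerate}
\end{proposition}

\begin{proof}
The map $\ev$ is affine. The sheaves $\Omega^j_{J/B}$, $\cN$, and $\cP_c$ come from $\mathbf G_m$-equivariant sheaves on the untwisted arc space. Their direct images, and those of their tensor constructions, therefore have the form $\bigoplus_w\Theta^w\boxtimes\mathcal F_w$ with $\mathcal F_w$ coherent on $X$. Call $w$ the weight. Since $\cO(\mathbf 0)|_{\mathbf 0}=\Theta$, we have the following bounds.
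\begin{itemize}
\item The sheaf $\Omega^j_{J/B}$ has weights $\geq0$, and its part of weight zero is $\Omega_X^j$.
\item The sheaf $\cN$ has weights $\geq1$.
\item The $a$th summand of $\cP_c$ has weights $\geq c_a+1$.
\end{itemize}
The sheaf $\Omega_J^{i+l}$ has a finite filtration with pieces $\Omega_B^{j'}\otimes\Omega_{J/B}^{i+l-j'}$. By Bott's formula, $H^q(B,\Omega_B^{j'}\otimes\Theta^w)=0$ for $w>0$ and $q<m$. So terms of positive weight do not contribute to cohomology in degrees less than $m$.

Now apply Lemma~\ref{lem:koszul} and Proposition~\ref{prop:symbols}. If $c\geq0$, all pieces have positive weight except for $\Omega^i_{B\times X}$, which occurs for $j=l=u=0$. This proves (a). For any $c$, only $u<m$ contributes, and for each $u$ there are only finitely many coherent pieces of weight $\leq0$. So $H^{i,q}(\gr_c)$ is finite dimensional.

The points occurring in $\gr_c$ satisfy $o(V)\geq-c$. By Lemma~\ref{lem:bounded}, there is an integer $b\geq0$ such that $\gr_c$ vanishes in degrees $\leq m$ unless all entries of $c$ are at least $-b$. To prove (b), it suffices to show that $S_a$ is bijective on $H^{i,q}(\gr_c)$ for such $c$, provided that $c_a\geq mb$.

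On the resolutions of Lemma~\ref{lem:koszul}, the map $S_a$ is induced by the quotient $\cP\to\cP/\ell$, where $\ell=\cO(\Delta_a+\mathbf 0)/\cO(\Delta_a)$. Its kernel has terms $G_c(\ell\otimes\wedge^{u-1}(\cP/\ell))[-u]$ with $u\geq1$. Proposition~\ref{prop:symbols} applies equally to these coefficients. For $u\leq m$, the weights are at least $c_a+1-mb>0$. The kernel thus has no cohomology in degrees $\leq m$, as desired.
\end{proof}

\begin{construction}
Let $\Gamma_X\in C^{n,n}(X)$ be the fundamental current of the graph of the evaluation map $J^0\to X$, placed at $e=0$. It is algebraic and so is a cocycle. It lies in both $\Fil_X^0$ and $\Fil_Y^0$. Define
\[\sigma_X\colon H^{i,q}(B\times X)\otimes\Lambda\to H^{i,q}(C),\qquad\sigma_X(v)=\tr_X(v\cdot\Gamma_X).\]
Define $\Gamma_Y$ and $\sigma_Y$ similarly.
\end{construction}

\begin{proof}[Proof of Theorem~\ref{thm:complex}]
By symmetry it is enough to treat $\sigma_X$. We will also show that $\sigma_X$ is strict for $\Fil_X$.

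Fix $i$, and consider the spectral sequence of $\Fil_X$. It is a spectral sequence of graded $k[S]$-modules, with $E_1^q=\bigoplus_cH^{i,q}(\gr_c)$. These modules are finitely generated for $q\leq n+1$, so the ascending chains of boundaries in them stabilize. All differentials into and out of degrees $q\leq n$ therefore vanish from some page on. The filtration is complete and exhaustive, so the spectral sequence converges strongly in these degrees \cite[\S7]{Boa}. That is, $H^{i,q}(C)$ is complete and separated, with associated graded module $E^q_\infty$.

The leading term of $\Gamma_X$ is the class of the graph of $J\to X$ in $D(J\times X)$. So the leading term of $\sigma_X(v)$ is $\ev^*v\in H^{i,q}(\gr_0)$. By Proposition~\ref{prop:graded}(a), the submodule
\[F^q=\bigoplus_{c\geq0}H^{i,q}(\gr_c)=H^{i,q}(B\times X)\otimes k[S]\]
of $E_1^q$ is free and consists of permanent cycles. The quotient $E_1^q/F^q$ is killed by a power of $S_1\cdots S_s$. Hence all differentials out of degrees $\leq n$ have torsion image. The boundaries in $E_1^q$ thus form a torsion module, which meets $F^q$ trivially.

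It follows that $\gr\,\sigma_X\colon F^q\to E_\infty^q$ is injective, with finitely generated torsion cokernel. So $\sigma_X$ is injective and strict. Its cokernel is a finitely generated $\Lambda$-module whose associated graded module has dimension less than $s$. The cokernel is therefore torsion.
\end{proof}

Comparing ranks and using the K\"unneth formula, we already see that $X$ and $Y$ have the same Hodge numbers.

\section{Approximation by algebraic cycles}

In this section, $J$, $\ev$, $\cZ_d$, the index, and $\Fil$ all refer to $Y$. The variety $X$ serves as a parameter. A congruence modulo $\Fil^R$ between cohomology classes means that their difference is represented by a cocycle in $\Fil^R$.

For $\varphi\in\CH^n(B\times Y\times X)$, put
\[\Gamma_Y\circ\varphi=\tr_Y\big(\varphi\cdot(\Gamma_Y\times[X])\big)\in H^{n,n}(C(X)).\]
The cycle $\varphi$ also induces an $H^{*,*}(B)$-linear map $\varphi_*\colon H^{i,q}(B\times X)\to H^{i,q}(B\times Y)$. The projection formula gives
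\begin{equation}\label{eq:compose}
\tr_X\big(v\cdot(\Gamma_Y\circ\varphi)\big)=\sigma_Y(\varphi_*v).
\end{equation}

\begin{lemma}\label{lem:move}
For every $R$, the class $\Gamma_Y\circ\varphi$ is congruent modulo $\Fil^R$ to an algebraic element of $\Fil^0C(X)$. This element can be chosen so that its image in $\gr^0$ has index $0$ and is a cycle on $J\times X$ in the class $\ev^*\varphi$.
\end{lemma}

\begin{proof}
Let $W_e\subset\cL_e\times Y$ be the closure of the graph of the evaluation map $\cZ_e\to Y$. Since $\rho$ is smooth, generic points of $\cZ_e$ lie in the stratum $\Sigma_0$. So $[W_e]=\iota_e(\Gamma_Y)$.

Fix $d\gg0$. Let $C'$ consist of the central currents, killed by $f$, at points of $W_e\times X$ with $e\leq d$. Give it the full differential $\sum\partial_{d'}$, discarding terms with $e\not\leq d$. By factorization and Lemma~\ref{lem:square}, this is a complex, and the maps $\iota_{d-e}$ embed it in the complex of currents supported on $W_d\times X$. This is a map of complexes of flasque $\Omega^*$-modules on $B\times Y\times X$.

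The scheme $W_d$ is pulled back from a finite level. Stratify $B\times Y$ by the fiber dimension at that level. By Chow's moving lemma, we may represent $\varphi$ by a cycle meeting the product of each stratum with $X$ properly. Its pullback then meets $W_d\times X$ properly.

Form the product $\varphi\cdot(\Gamma_Y\times[X])$ in the cohomology of $C'$ with supports over $\varphi$. There are no points over $\varphi$ of more than the expected dimension. So in this degree there are no coboundaries, and the product is a well-defined element of $C'$. For the same reason, its image under $\sum\iota_{d-e}$ is equal to the intersection cycle on $W_d\times X$. As $\iota_{d-e}$ is injective and preserves fundamental currents, the element is algebraic. Its part of index $0$ lies on the graphs themselves, where it is the pullback of $\varphi$.

By Lemma~\ref{lem:bubble}, all points occurring in $C'$ have $\tau\geq0$, and those of nonzero index have $h'\cdot c>0$. Projection to the part with $\tau=0$ is therefore a chain map from $C'$ to the quotient of $C(Y\times X)$ by the terms with $e\not\leq d$. In the relevant degree those terms lie in $\Fil^R$ if $d$ is large, by Lemma~\ref{lem:bounded}. Finally, $\tr_Y$ takes algebraic elements to algebraic elements.
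\end{proof}

\begin{lemma}\label{lem:approx}
For every $R\geq0$, there are $b\in\NN^s$ and a polynomial $\varphi\in\CH^n(B\times Y\times X)[S]$ such that
\[S^b\Gamma_X\equiv\Gamma_Y\circ\varphi\pmod{\Fil^{h'\cdot b+R}}.\]
\end{lemma}

\begin{proof}
By induction on $r\leq R$, we find $b$, $\varphi$, and an algebraic element $\alpha\in\Fil^{h'\cdot b+r}$ with
\[S^b\Gamma_X\equiv\Gamma_Y\circ\varphi+\alpha\pmod{\Fil^{h'\cdot b+R}}.\]
For $r=0$, take $b=0$, $\varphi=0$, and $\alpha=\Gamma_X$.

For the inductive step, note that only finitely many indices $c$ with $h'\cdot c=h'\cdot b+r$ occur in $\alpha$. After multiplying by a monomial and increasing $b$ accordingly, we may assume that they all lie in $\NN^s$. The part of $\alpha$ of index $c$ is a cycle of codimension $n$ on $J\times X$. By homotopy invariance of Chow groups, its class is $\ev^*\varphi_c$ for some $\varphi_c$.

Add $S^c\varphi_c$ to $\varphi$, and subtract from $\alpha$ the element which Lemma~\ref{lem:move} provides for $\varphi_c$, shifted by $S^c$. The congruence is preserved. The part of $\alpha$ of index $c$ is now a sum of divisors of functions $u_j\in k(\xi_j)^\times$. Place $\eta=\sum\dlog u_j\cdot[\xi_j]$ at index $c$. Each $\iota_d(\eta)$ has the same form as $\eta$, so $\delta\eta$ is algebraic. Up to sign, its leading term is the part of $\alpha$ of index $c$. Subtracting $\pm\delta\eta$ for each $c$ completes the induction.
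\end{proof}

\begin{proposition}\label{prop:poly}
There is a polynomial with coefficients in $\CH^n(X\times Y)$ which induces an isomorphism $H^{*,*}(X)\otimes k(S)\to H^{*,*}(Y)\otimes k(S)$.
\end{proposition}

\begin{proof}
We work in degrees $q\leq n$. By Theorem~\ref{thm:complex}, $A=\sigma_Y^{-1}\sigma_X$ is an invertible matrix over the fraction field of $\Lambda$. Let $\nu$ be the monomial valuation on this field with $\nu(S_a)=h'_a$. Choose $\lambda\neq0$ in $\Lambda$ killing the cokernel of $\sigma_Y$.

Take $b$ and $\varphi$ as in Lemma~\ref{lem:approx}. By \eqref{eq:compose}, the map $S^b\sigma_X-\sigma_Y\varphi_*$ has image in $\Fil^{h'\cdot b+R}$. Since $\sigma_Y$ is strict, the entries of $A-S^{-b}\varphi_*$ have valuation at least $R-\nu(\lambda)$. So $\varphi_*$ has nonzero determinant for $R\gg0$.

The map $\varphi_*$ is linear over $H^{*,*}(B)$. It is therefore block triangular with respect to the powers of the hyperplane class of $B$. The diagonal blocks are square, and are induced by the restriction of $\varphi$ to a fiber over $B$. This restriction is the required polynomial.
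\end{proof}

It remains to replace the polynomial by a single cycle. We use the argument of the Noether--Deuring theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\varphi$ be as in Proposition~\ref{prop:poly}, and let $\psi$ be a polynomial with the same property in the opposite direction. Choose bases of Hodge cohomology. The matrices of the coefficients of $\varphi$ and $\psi$ have entries in a finitely generated subring of $k$. Reduce modulo a maximal ideal of this subring at which the polynomials $\det\varphi$ and $\det\psi$ remain nonzero. We obtain matrices over a finite field, acting between vector spaces $M_X$ and $M_Y$.

Let $E\subset\mathrm{End}(M_X\oplus M_Y)$ be the $\mathbf F_p$-algebra generated by these matrices and the two projectors $\epsilon_X,\epsilon_Y$. It is finite. Choose a finite field $F$ and a point of $F^s$ at which the reduced determinants and all their Galois conjugates are nonzero. Evaluating $\varphi$ and $\psi$ there gives elements of $E_F=E\otimes_{\mathbf F_p}F$ which induce bijections between $M_X\otimes_{\mathbf F_p}F$ and $M_Y\otimes_{\mathbf F_p}F$. Both composites have finite order, so these bijections have inverses in $E_F$. Thus $\epsilon_XE_F\cong\epsilon_YE_F$ as right $E_F$-modules.

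Restricting scalars gives $(\epsilon_XE)^r\cong(\epsilon_YE)^r$, where $r=[F:\mathbf F_p]$. By the Krull--Schmidt theorem, $\epsilon_XE\cong\epsilon_YE$. So some element of $\epsilon_YE\epsilon_X$ is a bijection $M_X\to M_Y$. It is the reduction of the matrix of an integer combination $\Phi$ of composites of coefficients of $\varphi$ and $\psi$. Then $\Phi\in\CH^n(X\times Y)$, and $\det\Phi_*$ is nonzero because its reduction is nonzero.
\end{proof}

\section{Crystalline cohomology and the spectral sequences}

\begin{proof}[Proof of Theorem~\ref{thm:other}]
The cycle $\Phi$ has compatible classes in crystalline cohomology, in $H^{2n}(X\times Y,\Omega^{\geq n})$, and in $H^n(X\times Y,\Omega^n)$; see \cite{Gros}. The second class induces a map of Hodge-filtered de Rham complexes. Its associated graded map is $\Phi_*$, so it is a filtered equivalence. This identifies the Hodge--de Rham spectral sequences. The first class induces a map of perfect complexes over $W(k)$ whose reduction modulo $p$ is this equivalence. Part (a) follows from Nakayama's lemma.

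For Hochschild homology, write $\Phi=\sum n_j[T_j]$ and put $\alpha=\sum n_j[\cO_{T_j}]\in K_0(X\times Y)$. The integral transform with kernel $\alpha$ gives an $S^1$-equivariant map $\HH(X/k)\to\HH(Y/k)$. Under the K\"unneth equivalence, it is multiplication by the Chern character of $\alpha$, followed by the trace $\HH(X/k)\to k$.

The Chern character of $\cO_{T_j}$ lifts to Hochschild homology with supports in $T_j$. As $T_j$ has codimension $n$, we have $H^i_{T_j}(X\times Y,\Omega^i)=0$ for $i<n$. So the Chern character lifts to the $n$th step of the HKR filtration. Its leading term in $H^n_{T_j}(X\times Y,\Omega^n)$ can be computed at the generic point of $T_j$ with a Koszul complex. It is the cycle class, up to a sign depending only on $n$.

The HKR filtration of $\HH(X/k)$ ends with its $n$th step. On that step the trace is a nonzero multiple of the Serre trace, because the structure sheaf of a point has Euler characteristic one. Hence the transform preserves the HKR filtration, and its associated graded map is a nonzero multiple of $\Phi_*$. It is therefore a filtered equivalence, which identifies the HKR spectral sequences. As the underlying equivalence is $S^1$-equivariant, it also identifies the Tate spectral sequences.
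\end{proof}

\end{document}
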